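\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Gibbs}{\mathcal G}
\newcommand{\Br}{\mathcal B}
\newcommand{\Pe}{\mathcal P}
\newcommand{\Green}{\mathbf G}
\newcommand{\ba}{\mathbf a}
\newcommand{\sX}{\mathsf X}
\newcommand{\sE}{\mathsf E}
\newcommand{\sk}{\mathsf k}
\newcommand{\dd}{\mathrm d}
\newcommand{\SLE}{\mathrm{SLE}}
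\newcommand{\fin}{\hfill$\diamond$}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\title{\Large\scshape\bfseries Interacting spanning trees and their\\
scaling limit at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no finite-range interaction, however strong, drives the uniform
spanning tree of $\Z^2$ out of its universality class. Spanning trees are
weighted by an arbitrary translation-invariant finite-range Hamiltonian, which
may also couple them to a spin system. In every pure phase, the scaling limit
is the continuum uniform spanning tree, up to a linear change of coordinates.
Every pure phase can be selected by an infinitesimal field. In any Jordan
domain, the branches then converge to $\SLE_2$, the Peano curve converges to
the $\SLE_8$ loop, and the fermion correlation functions of the associated
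interacting fermionic discrete Gaussian free field converge to those of the
symplectic fermions. The linear map is needed even when the interaction has
all the symmetries of the lattice: we show that rotational symmetry can break
spontaneously.
\end{abstract}

{\small\noindent Keywords: {\it universality, Gibbs measures on spanning trees,
fermionic Gaussian free field, symplectic fermions, Schramm--Loewner
evolution, random conductances, homogenisation, symmetry breaking.}}

\tableofcontents

\section{Introduction}

\paragraph{Universality and (logarithmic) conformal field theory.}
The picture of planar critical phenomena that goes back to Belavin, Polyakov
and Zamolodchikov \cite{BPZ} contains two assertions. The scaling limit of a
critical lattice model should be a conformal field theory (CFT), and this
limit should not depend on the details of the microscopic interaction. The
first assertion has been confirmed for a number of exactly solvable models,
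among them dimers \cite{Ken}, the Ising model \cite{Smi,CHI}, the uniform
spanning tree (UST) \cite{Sch,LSW} and, recently, the six-vertex height
function \cite{DKLM}.

The UST is a basic example in which the CFT is logarithmic. Its edge
probabilities are correlation functions of the fermionic discrete Gaussian
free field (fDGFF). Adame-Carrillo and Ruszel \cite{AR} matched the local
fields of the fDGFF with those of the symplectic fermions, a theory of central
charge $-2$ \cite{Kau,Ada}, and proved that their correlation functions
converge. On the geometric side, the branches of the tree converge to $\SLE_2$
and its Peano curve to $\SLE_8$ \cite{LSW}. Both descriptions depend on the
model being free: the first uses Wick's formula and the second uses Wilson's
algorithm.

The second assertion is much less understood. For trees, one may change the
underlying weighted graph \cite{YY,BLR}. This preserves both tools, whereas an
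interaction between edges destroys them. Interactions that break solvability
have been treated for the Ising energy field \cite{GGM}, for the dimer height
function \cite{GMT} and, in a recent preprint, for the Ising interface
\cite{OAI}. These results require the interaction to be small. Without a small
parameter, one knows the asymptotically Pfaffian structure of boundary
correlations in finite-range Ising ferromagnets \cite{ADTW}, and Gaussian
limits for classes of real-valued gradient fields \cite{BS,BCS}. We are not
aware of a lattice model whose SLE limit has been identified under all
finite-range interactions. A strong interaction can cause phase transitions,
and it is not clear beforehand that the model even remains critical.

\paragraph{Contribution and discussion.}
We settle this question for spanning trees. A spanning tree $T$ of the square
lattice is given the weight
\[
  \exp\Big(\sum_{x} f(T-x)\Big),
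\]
where $f$ is an \emph{arbitrary} real function of finitely many edges. We also
allow $f$ to depend on auxiliary spins, which are then summed over. There is no
assumption of smallness, sign or symmetry. A pure phase is an ergodic
translation-invariant Gibbs state. Informally, the first result is the
following.

\medskip\noindent\textsc{\textbf{Theorem 1.}}
{\itshape For every interaction and every pure phase $\mu$, there is a linear
map $A_\mu$ such that $\delta A_\mu T$ converges in law, as
$\delta\downarrow0$, to the whole-plane continuum UST.}
\medskip

In a bounded domain one must first say which phase fills the domain. If there
is only one pure phase, nothing needs to be done. This is the case after almost
every perturbation of the interaction by arbitrarily small, rapidly decaying
terms. In general, each pure phase can be selected by a field that vanishes
with the mesh size.

\medskip\noindent\textsc{\textbf{Theorem 2.}}
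{\itshape Suppose that the phase $\mu$ is selected. In every Jordan domain
$\Omega$, after applying $A_\mu$, the branches of the wired tree converge
jointly to $\SLE_2$ curves and its Peano curve converges to the $\SLE_8$ loop.
Moreover, for a constant $\kappa_\mu>0$, the interacting fDGFF satisfies
\[
 \kappa_\mu^{\,n}\,\Big\langle\prod_{i=1}^n
 \xi(z_i^\delta)\theta(w_i^\delta)\Big\rangle
 \ \xrightarrow{\ \delta\downarrow0\ }\
 \Big\langle\prod_{i=1}^n\boldsymbol\xi(A_\mu z_i)
 \boldsymbol\theta(A_\mu w_i)\Big\rangle^{\textnormal{SyFe}}_{A_\mu\Omega}.
\]}

These theorems cover phases in which a symmetry of the model is broken, and
the scaling limit can depend on the phase.

\medskip\noindent\textsc{\textbf{Theorem 3.}}
{\itshape There is a nearest-neighbour interaction between a tree and a spin
system that has all the symmetries of the square lattice, and that has a pure
phase $\mu$ for which $A_\mu$ is not conformal.}
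\medskip

The precise statements are Theorems~\ref{thm: plane}, \ref{thm: domain}
and~\ref{thm: rods}.

The starting point is an exact identity. It shows that every such model is a
mixture of \emph{free} spanning trees whose edge conductances are random and
uniformly elliptic (Proposition~\ref{prop: hidden}). The strength of the
interaction only affects the ellipticity constant. The law of the conductances
carries a Laplacian determinant as a weight. It has long-range dependence, may
be ordered or critical, and is not stationary in a bounded domain. We therefore
prove homogenisation by an argument that uses no mixing, only the spatial
averages of this law.

The identity is a many-body form of the discrete Hubbard--Stratonovich
transformation of Hirsch \cite{Hir}. The strategy of writing a non-Gaussian
model as a mixture of Gaussian ones, and homogenising in each ergodic state, is
due to Biskup and Spohn \cite{BS}, building on \cite{BK}; see also \cite{BCS}.
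For gradient fields, the existence of the mixture is a restriction on the
potential. For trees it turns out to be no restriction at all. To pass from
random walks to $\SLE_2$ we use a theorem of Yadin and Yehudayoff \cite{YY}.
The proof of Theorem~3 is an induction on scales in the spirit of
Pirogov--Sinai theory \cite{Zah}. Since the tree remains massless, we replace
the cluster expansion by an entropy inequality.

We do not treat hard constraints, and we do not decide which individual
interactions have a unique phase. On the CFT side we obtain the fundamental
fermions, but not the composite lattice fields of \cite{AR}; see
Remark~\ref{rmk: scope}.

\paragraph{Organisation of the paper.}
Section~\ref{sec: background} describes the limiting objects and collects the
estimates that we need for weighted graphs. In Section~\ref{sec: model} we
define the interacting model and construct its hidden conductances.
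Section~\ref{sec: results} contains the precise results and some applications.
The remaining proofs are in Section~\ref{sec: proofs}.

\section{Background}\label{sec: background}

\subsection{The symplectic fermions and the continuum tree}
\label{subsec: continuum}

Let $\Omega$ be a bounded simply-connected domain and $\Green_\Omega$ the
Dirichlet Green's function of $-\Delta$. The ground fermions of the symplectic
fermions CFT have the correlation functions
\[
 \Big\langle\prod_{i=1}^n\boldsymbol\xi(z_i)\boldsymbol\theta(w_i)
 \Big\rangle^{\textnormal{SyFe}}_{\Omega}
 =(4\pi)^n\det\big(\Green_\Omega(z_i,w_j)\big)_{i,j=1}^n .
\]
Together with the operator product expansions, they determine all correlation
functions of the theory, up to the additive constant in the logarithmic partner
of the identity \cite[Theorem~3.1]{Ada}.

Curves and loops are compared in the uniform distance modulo increasing
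reparametrisation, and compact sets of curves in the induced Hausdorff
distance, as in \cite{ABNW}. These spaces are complete and separable.

Suppose that $\partial\Omega$ is locally connected and $z\in\Omega$. Take
radial $\SLE_2$ in the unit disc $\D$, with a uniform starting point, and map
it conformally to $\Omega$ with $0\mapsto z$. The reversal of this curve is the
\textbf{$\SLE_2$ arc} from $z$ in $\Omega$. Almost surely it is simple, meets
$\partial\Omega$ only at its endpoint, and avoids any prescribed point of
$\Omega\setminus\{z\}$ \cite{RS,LSW}.

Now let $\Omega$ be a Jordan domain and $(z_j)$ a dense sequence of distinct
points in it. Put $\Omega_1=\Omega$. Recursively, let $\alpha_j$ be an $\SLE_2$
arc from $z_j$ in $\Omega_j$, and put $\Omega_{j+1}=\Omega_j\setminus\alpha_j$.
From each point of $F_k=\partial\Omega\cup\alpha_1\cup\dots\cup\alpha_k$, a
unique \textbf{branch} leads along the arcs to $\partial\Omega$; for a boundary
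point it is constant. Let $\Br_k$ be the set of these branches and $\Pe_k$ the
anticlockwise boundary loop of $\Omega_{k+1}$.

As $k\to\infty$, the pair $(\Br_k,\Pe_k)$ converges in law to a conformally
invariant pair $(\Br_\Omega,\Pe_\Omega)$. This is the wired \textbf{continuum
UST} and its \textbf{Peano loop}, the space-filling loop version of $\SLE_8$
\cite{Sch,LSW,MS}. The whole-plane continuum UST $\Br_\C$ is the limit of
$\Br_{R\D}$ as $R\to\infty$, with curves compared in the spherical metric. The
existence of both limits also follows from Section~\ref{sec: proofs}, applied
to unit conductances.

\subsection{Tools of discrete potential theory}\label{subsec: tools}

We identify $\delta\Z^2$ with $\Z^2$ whenever the scale plays no role. For a
finite vertex set $V$, let $E(V)$ be the set of edges with an endpoint in $V$.
A \textbf{wired tree} on $V$ is a subset of $E(V)$ that becomes a spanning tree
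when all vertices outside $V$ are identified.

A \textbf{discrete domain} is a finite $V\subset\delta\Z^2$ whose complement is
connected. We write $V^\delta\to\Omega$ if
\begin{itemize}
\item the sets $V^\delta$ are uniformly bounded;
\item the vertices in any compact subset of $\Omega$ eventually belong to
$V^\delta$;
\item every point of $\partial\Omega$ is a limit of vertices outside $V^\delta$.
\end{itemize}
We speak of a \textbf{Jordan approximation} of a Jordan domain $\Omega$ if
$V^\delta$ is the set of vertices strictly inside a simple lattice polygon, and
these polygons converge to $\partial\Omega$ as loops. This implies
$V^\delta\to\Omega$. For a wired tree $T$, we then let $\Br(T)$ be the set of
branches from all vertices inside or on the polygon. We let $\Pe(T)$ be the
anticlockwise boundary loop of the interior of the polygon slit along $T$.

Conductances $c=(c_e)$ are \textbf{$\Lambda$-elliptic} if they lie in
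$[\Lambda^{-1},\Lambda]$. Edges are oriented rightwards or upwards, and
$\nabla u(e)$ is the increment of $u$ along $e$. We put
$\En(u,v)=\sum_ec_e\nabla u(e)\nabla v(e)$ and $\En(u)=\En(u,u)$; a subscript
restricts the sum to a region. Let $L_{c,V}$ be the matrix of $\En$ on functions
vanishing outside $V$, and $\Green_{c,V}$ its inverse. Harmonic functions and
random walks always refer to $c$.

The \textbf{$c$-weighted tree} of a finite graph has probabilities proportional
to $\prod_{e\in T}c_e$. We use the following classical facts
\cite[Chapters~2 and~4]{LP}.
\begin{itemize}
\item The total weight of the wired trees on $V$ is $\det L_{c,V}$.
\item An edge $e$ is present with probability $c_e$ times the effective
resistance between its ends.
\item Identifying two vertices multiplies the total weight by the effective
resistance between them, and makes the tree stochastically smaller.
\item The tree can be sampled by successive loop-erased walks, with any root
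and any order of starting points (Wilson's algorithm).
\end{itemize}

In the next lemma $\delta=1$, $B_r=[-r,r]^2\cap\Z^2$, and $\partial B_r$ is the
outer cycle of $B_r$. A \textbf{boundary identification} of $B_R$ is a graph
obtained by gluing together some of the vertices of $\partial B_R$.

\begin{lemma}\label{lemma: estimates}
Let $c$ be $\Lambda$-elliptic and $R\ge4r\ge4$. The following hold with
$C=C(\Lambda)$.
\begin{enumerate}
\item[(a)] If $|h|\le1$ and $h$ is harmonic in the interior of $B_R$, then
$\En_{B_{R/2}}(h)\le C$ and $\osc_{B_r}h\le C/\sqrt{\log(R/r)}$.
\item[(b)] If an unbounded connected vertex set $\Gamma$ meets $B_r$, the walk
from $0$ reaches $\partial B_R$ before $\Gamma$ with probability at most
$C/\sqrt{\log(R/r)}$.
\item[(c)] For $x\ne y$ we have
$\Green_{c,V}(x,y)\le\Lambda(\diam V+1)/|x-y|_\infty$.
\item[(d)] The $c$-weighted trees of any two boundary identifications of $B_R$,
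restricted to $B_r$, are at total variation distance at most $C/\log(R/r)$.
\item[(e)] In any such tree, $0$ is joined to a given neighbour by a path
avoiding $\partial B_R$ with probability at least $1-C/\sqrt{\log R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u$ is harmonic, or non-negative and subharmonic, in the interior of
$B_{2r}$, then Caccioppoli's inequality reads
\begin{equation}\label{eq: cacc}
 \En_{B_r}(u)\le Cr^{-2}\sum_{x\in B_{2r}}u(x)^2 .
\end{equation}
For any $u$, Cauchy--Schwarz gives
$(\osc_{\partial B_\rho}u)^2\le 8\rho\Lambda\,\En_{\partial B_\rho}(u)$.
Dividing by $\rho$ and summing, we get, for $R'\ge2r$,
\begin{equation}\label{eq: CL}
 \min_{r\le\rho\le R'}\big(\osc_{\partial B_\rho}u\big)^2
 \le \frac{C\,\En_{B_{R'}}(u)}{\log(R'/r)} .
\end{equation}
These two inequalities and the maximum principle give (a). For (b), apply them
to the probability in question, as a function $u$ of the starting point. This
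function is subharmonic and vanishes somewhere on each $\partial B_\rho$ with
$\rho\ge r$, so $u(0)\le\osc_{\partial B_\rho}u$.

For (c), put $g=\Green_{c,V}(\cdot,y)$ and $M=g(x)$, and assume $M>0$. Then
$\En(g\wedge M)\le\En(g,g\wedge M)=M$. By the maximum principle, $g\wedge M=M$
along a path from $x$ to $y$. This path meets at least $|x-y|_\infty$ rows, or
that many columns. Along each of them, $g\wedge M$ falls to $0$ within
$\diam V+1$ steps. Hence $M\ge|x-y|_\infty M^2/(\Lambda(\diam V+1))$.

For (d), every such tree lies stochastically between the fully wired one and
the one without identifications. It therefore suffices to bound the difference
of their expected numbers of edges in $B_r$. Let $(h_k)$ be an
$\En_{B_R}$-orthonormal basis of the functions that vanish at $0$ and are
harmonic in the interior of $B_R$. The two effective resistances across $e$
differ by $\sum_k|\nabla h_k(e)|^2$. The difference to be bounded is thus
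\[
 \sum_k\En_{B_r}(h_k)\le C\max_{x\in B_{2r}}\sum_kh_k(x)^2
 =C\max_{x\in B_{2r}}\ \sup_{h\in\operatorname{span}(h_k)}
 \frac{h(x)^2}{\En_{B_R}(h)}\le\frac{C}{\log(R/r)},
\]
by \eqref{eq: cacc} and \eqref{eq: CL}.

For (e), root Wilson's algorithm at $0$. The failure probability for the
neighbour $y$ is at most $u(y)$, where $u$ is the probability of reaching
$\partial B_R$ before $0$. Comparing $u$ with
$\log(1+|x|_\infty)/\log(1+R)$ gives $u(y)^2\le\Lambda\En_{B_R}(u)\le C/\log R$.
\end{proof}

The last tool is the theorem of Yadin and Yehudayoff.

\begin{thm}[{\cite[Theorem~1.1]{YY}}]\label{thm: YY}
Let $G$ be a connected, locally finite weighted graph, drawn in $\C$ with
straight edges so that vertex-disjoint edges do not meet. Suppose that $0$ is a
vertex and that compact sets contain finitely many vertices. Let
$\lambda_n\to0$. If the walk on $\lambda_nG$, started at $0$ and stopped on
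leaving $\D$, converges in law as a curve to Brownian motion, then the
loop-erasure of its reversal converges in law to radial $\SLE_2$ in $\D$ with a
uniform starting point.
\end{thm}

The loop-erasure of the reversal has the same law as the reversal of the
loop-erasure \cite[Lemma~7.2.1]{Law}. So the conclusion says that the
loop-erased walk converges to the $\SLE_2$ arc.

\section{Interacting spanning trees}\label{sec: model}

\subsection{The model and its pure phases}

Fix $q\ge0$. Let $\sX$ be the disjoint union of the edge set $\sE$ of $\Z^2$
and of $\Z^2\times\{1,\dots,q\}$. A \textbf{configuration} is an element
$s\in\{\pm1\}^{\sX}$. We write $s=(T,\tau)$, where $T=\{e\in\sE:s_e=1\}$ and
$\tau$ collects the remaining variables, called \textbf{spins}. For $q=0$ there
are no spins. For finite $S\subset\sX$, let $s_S=\prod_{u\in S}s_u$.

An \textbf{interaction} is a translation-invariant family $J=(J_S)$ of real
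numbers, indexed by the non-empty finite subsets of $\sX$, such that
\[
 \|J\|\coloneqq\max_{u\in\sX}\sum_{S\ni u}|J_S|^{1/|S|}<\infty .
\]
This quantity is subadditive, so it defines a metric on interactions. We say
that $J$ has \textbf{finite range} if it vanishes outside finitely many
translation classes. Expanding in monomials shows that the sum of the
translates of any local function is, up to a constant, of this form. For finite
$Y\subset\sX$, we define the continuous function
\[
 H_Y(s)=\sum_{S\cap Y\ne\emptyset}J_Ss_S .
\]

For a discrete domain $V$, let $\sX(V)$ consist of $E(V)$ and the spins at
vertices of $V$. A \textbf{boundary condition} $\eta$ is any assignment of
signs to the other variables. The measure $\P_V^{J,\eta}$ lives on the
configurations that extend $\eta$ and for which $T\cap E(V)$ is a wired tree.
Its probabilities are proportional to $e^{H_{\sX(V)}(s)}$.

A \textbf{Gibbs state} is a probability measure on configurations with two
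properties. First, $T$ is almost surely a spanning tree of $\Z^2$. Second, for
every finite $Y$, the conditional law given the variables outside $Y$ is
proportional to $e^{H_Y}$ on the completions in which $T$ is a spanning tree.
We denote by $\Gibbs(J)$ the convex set of translation-invariant Gibbs states.
Its ergodic elements are the \textbf{pure phases}.

For a rectangle $Q\subset V$, let $\P_V^{J,\eta}[Q]$ be the law of the
configuration seen from a uniformly chosen vertex of $Q$. The next lemma,
proved in Section~\ref{subsec: proof phases}, shows that the definition above
captures all thermodynamic limits of these measures. In particular, the tree
cannot fall apart in the limit.

\begin{lemma}\label{lemma: limits}
Let $\|J^n-J\|\to0$. Let $\mu_n$ be an element of $\Gibbs(J^n)$, or let
$\mu_n=\P_{V_n}^{J^n,\eta_n}[Q^n]$ with both sides of $Q^n$ tending to infinity
in lattice units. Then every weak limit point of $(\mu_n)$ lies in $\Gibbs(J)$.
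The set $\Gibbs(J)$ is non-empty and compact, and its extreme points are the
pure phases.
\end{lemma}

\subsection{The interacting fDGFF}

As in \cite{AR}, take Grassmann generators $\xi(x),\theta(x)$ for $x\in V$, and
set them to zero outside $V$. The elements
$n_e=\frac1{4\pi}\nabla\xi(e)\nabla\theta(e)$ commute and square to zero. We
define
\[
 W=\sum_{F\subset E(V)}\ \sum_\tau e^{H_{\sX(V)}(F,\tau)}\prod_{e\in F}n_e,
 \qquad
 \langle O\rangle_V^{J,\eta}
 =\frac{\iint O\,W\,\dd\xi\,\dd\theta}{\iint W\,\dd\xi\,\dd\theta},
\]
where the variables outside $\sX(V)$ are given by $\eta$. For $J=0$, the element
$W$ is proportional to $\exp(\sum_en_e)$, and we recover the fDGFF.

The denominator is $(4\pi)^{-|V|}$ times the partition function of
$\P_V^{J,\eta}$. Likewise, $\frac1{4\pi}\langle\xi(z)\theta(w)\rangle_V^{J,\eta}$
is a ratio of partition functions. Its numerator counts, with their Boltzmann
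weights, the two-component spanning forests of the wired graph in which $z$ and
$w$ are both separated from the boundary.

\subsection{Hidden conductances}\label{subsec: hidden}

Let $S$ satisfy $J_S\neq0$ and contain $m\ge1$ edges. Put
$\rho_S=|\tanh J_S|^{1/m}<1$. Let $\Sigma_S(\tau)$ be the set of the $2^{m-1}$
sign vectors $\sigma_S=(\sigma_{S,e})_{e\in S\cap\sE}$ whose product equals
$\sgn(J_S)\,s_{S\setminus\sE}$. The product over any non-empty proper subset of
the coordinates averages to zero on $\Sigma_S(\tau)$. Since
$e^{J_Ss_S}=\cosh J_S\,(1+s_S\tanh J_S)$, we obtain
\begin{equation}\label{eq: HS}
 e^{J_Ss_S}=\frac{\cosh J_S}{2^{m-1}}\sum_{\sigma_S\in\Sigma_S(\tau)}\
 \prod_{e\in S\cap\sE}\big(1+\rho_S\,\sigma_{S,e}\,s_e\big).
\end{equation}
Every summand is positive, whatever the sign and size of $J_S$.

Given $s$, choose the vectors $\sigma_S$ independently, with probabilities
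proportional to the summands in \eqref{eq: HS}. Call this law
$\sk(\dd\sigma\,|\,s)$. The \textbf{hidden conductances} are
\[
 c_e=\prod_{S\ni e}\frac{1+\rho_S\,\sigma_{S,e}}{1-\rho_S\,\sigma_{S,e}} .
\]
Since $\rho_S<1$ and $\sum_{S\ni e}\rho_S\le\|J\|$, they are $\Lambda$-elliptic
for a deterministic $\Lambda=\Lambda(J)$. Moreover,
$|\rho_S(J)-\rho_S(J')|\le|J_S-J'_S|^{1/|S|}$. Hence $\Lambda$ is locally
bounded in $J$, and the conditional law of finitely many conductances depends
continuously on $(s,J)$. From now on, all our measures are extended by $\sk$.

\begin{prop}\label{prop: hidden}
Under $\P_V^{J,\eta}$, given $(\tau,\sigma)$, the tree is the $c$-weighted wired
tree on $V$, and
\begin{equation}\label{eq: fermions}
 \Big\langle\prod_{i=1}^n\xi(z_i)\theta(w_i)\Big\rangle_V^{J,\eta}
 =(4\pi)^n\,\E_V^{J,\eta}\Big[\det\big(\Green_{c,V}(z_i,w_j)\big)_{i,j=1}^n\Big].
\end{equation}
Under a Gibbs state, given $(\tau,\sigma)$ and the edges not contained in $B_R$,
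the tree in $B_R$ is the $c$-weighted tree of a boundary identification.
\end{prop}

\begin{proof}
Let $Y\subset\sX$ be finite, and let $s^0$ be obtained from $s$ by removing from
$T$ all edges in $Y$. By \eqref{eq: HS},
\[
 e^{H_Y(s)}\,\sk(\dd\sigma\,|\,s)
 =\Big(\prod_{e\in T\cap Y}c_e\Big)\,e^{H_Y(s^0)}\,\sk(\dd\sigma\,|\,s^0).
\]
Indeed, this holds for each $S$ separately, and the products over $S$ converge
uniformly. On the right, only the first factor depends on $T\cap Y$. This
proves both statements about conditional laws.

Take $Y=\sX(V)$, and let $\pi$ be the measure
$e^{H_Y(s^0)}\sk(\dd\sigma\,|\,s^0)$ on pairs $(\tau,\sigma)$. The identity holds
for all edge sets, not only trees, so
\[
 W=\int\prod_{e\in E(V)}(1+c_en_e)\,\dd\pi
  =\int\exp\Big(\sum_{e\in E(V)}c_en_e\Big)\dd\pi .
\]
For fixed $c$, the Gaussian Berezin integral of $\prod_i\xi(z_i)\theta(w_i)$
equals
\[
 (4\pi)^{n-|V|}\det L_{c,V}\,\det\big(\Green_{c,V}(z_i,w_j)\big)_{i,j=1}^n .
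\]
The law of $(\tau,\sigma)$ is proportional to $\det L_{c,V}\,\dd\pi$, and
\eqref{eq: fermions} follows.
\end{proof}

Let $\mu$ be a pure phase. The field $c$ is a factor of the product of $\mu$
with an i.i.d.\ field, so it is stationary and ergodic. We identify $p\in\R^2$
with the function that equals $p_1$ on horizontal edges and $p_2$ on vertical
edges. The \textbf{effective conductivity} $\ba_\mu$ is the symmetric matrix
given by
\begin{equation}\label{eq: abar}
 p\cdot\ba_\mu p=\inf_\psi\ \E_\mu\sum_{e}c_e\big(p+\nabla\psi\big)(e)^2 .
\end{equation}
Here $e$ runs over the two edges leaving $0$ rightwards and upwards, and $\psi$
over the bounded stationary functions of $c$ on vertices. Taking $\psi=0$ and
using Cauchy--Schwarz, respectively, we see that
\begin{equation}\label{eq: means}
 \sum_e\frac{p(e)^2}{\E_\mu[c_e^{-1}]}\ \le\ p\cdot\ba_\mu p\ \le\
 \sum_e\E_\mu[c_e]\,p(e)^2 .
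\end{equation}
In particular $\ba_\mu$ is positive definite. We set
\[
 \kappa_\mu=\sqrt{\det\ba_\mu},\qquad A_\mu=(\ba_\mu/\kappa_\mu)^{-1/2}.
\]
The Dirichlet Green's function of $-\nabla\cdot\ba_\mu\nabla$ in $\Omega$ is then
$\kappa_\mu^{-1}\Green_{A_\mu\Omega}(A_\mu z,A_\mu w)$.

\section{Results}\label{sec: results}

Throughout this section, $J$ is an arbitrary interaction.

\subsection{Scaling limit of pure phases}

If a spanning tree of $\Z^2$ has one end, each vertex has a unique branch to
infinity. We let $\Br(T)$ be the set of these branches together with the
constant curve $\infty$, viewed on the sphere.

\begin{thm}\label{thm: plane}
Let $\mu$ be a pure phase of $J$. Then $T$ has one end almost surely, and
$\delta A_\mu\Br(T)$ converges in law to $\Br_\C$ as $\delta\downarrow0$.
\end{thm}

\begin{rmk}
If both $J$ and $\mu$ are invariant under a quarter turn, then so are the law of
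$c$ and the matrix $\ba_\mu$. In that case $A_\mu$ is the identity.\fin
\end{rmk}

\subsection{Scaling limit in domains}

We say that a family $(J^\delta)$ \textbf{selects} the pure phase $\mu$ of $J$ if
$\|J^\delta-J\|\to0$ and
\[
 \P_{V^\delta}^{J^\delta,\eta^\delta}[Q\cap\delta\Z^2]\longrightarrow\mu
 \qquad\text{weakly as }\delta\downarrow0 .
\]
This is required for every axis-parallel square $Q\subset\C$, all discrete
domains $V^\delta\supset Q\cap\delta\Z^2$, and all boundary conditions
$\eta^\delta$. Such a family always exists.

\begin{prop}\label{prop: selection}
Let $\mu$ be a pure phase of $J$.
\begin{enumerate}
\item[(a)] If $\mu$ is the only pure phase, the constant family $J^\delta=J$
selects it.
\item[(b)] In all cases, there are finite-range interactions $K^\delta$ such that
$(J+K^\delta)$ selects $\mu$.
\item[(c)] Let $S_1,S_2,\dots$ represent the translation classes of non-empty
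finite subsets of $\sX$, and let $b_k>0$ satisfy
$\sum_k|S_k|\,b_k^{1/|S_k|}<\infty$. Add to the couplings of the $k$-th class a
uniform variable in $[-b_k,b_k]$, independently for each $k$. The resulting
interaction almost surely has only one pure phase.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm: domain}
Suppose that $(J^\delta)$ selects $\mu$, and let the boundary conditions
$\eta^\delta$ be arbitrary. Write $A=A_\mu$.
\begin{enumerate}
\item[(i)] Let $\Omega$ be bounded and simply connected, and let
$V^\delta\to\Omega$. If $z^\delta$ denotes a vertex closest to $z$, then
\[
 \kappa_\mu^{\,n}\,\Big\langle\prod_{i=1}^n\xi(z_i^\delta)\theta(w_i^\delta)
 \Big\rangle_{V^\delta}^{J^\delta,\eta^\delta}
 \ \xrightarrow{\ \delta\downarrow0\ }\
 \Big\langle\prod_{i=1}^n\boldsymbol\xi(Az_i)\boldsymbol\theta(Aw_i)
 \Big\rangle^{\textnormal{SyFe}}_{A\Omega},
\]
uniformly on compact sets of $2n$-tuples of distinct points of $\Omega$.
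\item[(ii)] Let $(V^\delta)$ be a Jordan approximation of a Jordan domain
$\Omega$, and let $T^\delta$ be the wired tree under
$\P_{V^\delta}^{J^\delta,\eta^\delta}$. Then
\[
 \big(A\,\Br(T^\delta),\,A\,\Pe(T^\delta)\big)
 \ \xrightarrow{\ \delta\downarrow0\ }\
 \big(\Br_{A\Omega},\Pe_{A\Omega}\big)\qquad\text{in law.}
\]
\end{enumerate}
\end{thm}

The interaction and the phase thus enter these limits through the three entries
of $\ba_\mu$ alone. Two parameters fix the complex structure, and the third
normalises the fermions.

\begin{rmk}\label{rmk: scope}
The correspondence of \cite{AR} between \emph{all} local fields and the
symplectic fermions cannot hold in this generality. For instance, the spins may
form an independent critical Ising model, which contributes fields of its own.

It also matters that the interaction sees the tree as an unoriented graph.
Under Temperley's bijection, a local dimer interaction generally depends on the
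direction in which each edge points to the root. This is not a local function
of $T$, and the exponents of interacting dimers do vary with the coupling
\cite{GMT}.\fin
\end{rmk}

\subsection{Applications to probabilistic models}

\begin{ex}[Degree weights]
Fix $w_1,\dots,w_4>0$ and give $T$ the weight $\prod_xw_{\deg_T(x)}$. Taking
$w_2$ large makes almost every vertex have degree two, so that the tree locally
resembles a Hamiltonian path. Nevertheless, by Theorem~\ref{thm: plane}, every
pure phase converges to a linear image of the continuum UST, for all values of
the weights.\fin
\end{ex}

\begin{ex}[Stiff dense polymers]
The Peano curve of $T$, drawn at distance $1/4$ from the tree, is a Hamiltonian
walk on the Manhattan lattice. It turns at the corner between two adjacent
perpendicular edges $e,e'$ exactly when $s_e=s_{e'}$. A bending energy is
therefore a pair interaction. By Theorem~\ref{thm: domain}, in any selected
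phase and for any rigidity, the polymer converges to a linear image of the
$\SLE_8$ loop.\fin
\end{ex}

\paragraph{A tree among rods.}
Take $q=1$, and think of $\tau_x=+1$ as a horizontal rod at $x$ and of
$\tau_x=-1$ as a vertical one. Let $o_e=+1$ for horizontal edges and $o_e=-1$ for
vertical edges. For each edge $e=xy$, set
\begin{equation}\label{eq: rods}
 J_{\{x,y\}}=\beta/2,\qquad J_{\{e,x\}}=J_{\{e,y\}}=o_e/4,
\end{equation}
and let all other couplings vanish. Neighbouring rods prefer to be parallel, and
tree edges prefer to be parallel to the rods at their ends. A quarter turn
exchanges the two kinds of rods, and the model is invariant under all
symmetries of $\Z^2$.

\begin{thm}\label{thm: rods}
For all sufficiently large $\beta$, the interaction \eqref{eq: rods} has a pure
phase $\mu$ with $(\ba_\mu)_{11}>1>(\ba_\mu)_{22}$. In particular, $A_\mu$ is not
conformal.
\end{thm}

A quarter turn of $\mu$ is a second pure phase, and the two phases have
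different limits in Theorem~\ref{thm: domain}(i). The model is conformally
invariant in each of them, but it chooses its complex structure spontaneously.

\section{Proofs}\label{sec: proofs}

Section~\ref{subsec: proof phases} deals with Gibbs states and
Section~\ref{subsec: homog} with homogenisation. The three theorems are proved
in Sections~\ref{subsec: proof domain}--\ref{subsec: proof rods}.

\subsection{Proofs of Lemma~\ref{lemma: limits} and
Proposition~\ref{prop: selection}}\label{subsec: proof phases}

\begin{proof}[Proof of Lemma~\ref{lemma: limits}]
Let $\mu$ be a limit point. It is translation invariant, and $T$ has no cycles.
In the finite-volume case, any fixed box around the chosen vertex lies in $V_n$
with probability tending to one. Proposition~\ref{prop: hidden} and
Lemma~\ref{lemma: estimates}(e) therefore show that, under $\mu$, two given
neighbours are joined within distance $R$ with probability at least
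$1-C/\sqrt{\log R}$. So $T$ is a spanning tree.

Fix a finite set $Y$ and two assignments $y,y'$ of signs to it. Let $N_R$ be the
following event for the variables outside $Y$: with either assignment, the edges
present in $B_R$ form a forest that connects all endpoints of the edges of $Y$.
On $N_R$, the two forests induce the same partition of $B_R$. Exchanging $y$ and
$y'$ thus preserves the property of being a spanning tree, or a wired tree on a
set containing $B_R$. Hence, for every local function $g$ of the variables
outside $Y$,
\[
 \int g\,\one_{N_R}\one\{s|_Y=y\}\,e^{-H_Y}\dd\mu
 =\int g\,\one_{N_R}\one\{s|_Y=y'\}\,e^{-H_Y}\dd\mu .
\]
Indeed, this holds for $\mu_n$ up to $o(1)$, and the integrands are continuous.
Given that one completion is a spanning tree of $\Z^2$, the events $N_R$ increase
to the event that both are. Letting $R\to\infty$ gives the Gibbs property.

It follows that $\Gibbs(J)$ is non-empty and compact. Under an invariant measure,
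each invariant event agrees almost surely with a tail event
\cite[Proposition~14.9]{Geo}, and conditioning on a tail event preserves the
Gibbs property. So the extreme points of $\Gibbs(J)$ are ergodic. Conversely,
ergodic measures are extreme among all invariant measures.
\end{proof}

For a finite-range interaction $K$, let $f_K=\sum K_Ss_S$, with one term for
each translation class.

\begin{lemma}\label{lemma: monotone}
If $\nu\in\Gibbs(J)$ and $\nu'\in\Gibbs(J+K)$, then $\nu'(f_K)\ge\nu(f_K)$.
\end{lemma}

\begin{proof}
Let $Y$ consist of the edges and spins in $B_n$. Let $Z_n^s(J)$ be the sum of
$e^{H_Y}$ over the spanning-tree completions of $s|_{\sX\setminus Y}$. We claim
that $\log Z_n^s(J)$ varies by $o(n^2)$ as $s$ ranges over all spanning-tree
configurations.

Dropping the terms with $S\not\subset Y$ changes $H_Y$ by $o(n^2)$. By
\eqref{eq: HS}, what remains is a positive combination of total weights of
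$c$-weighted trees, with $c$ elliptic. The coefficients do not depend on $s$,
which now enters only through a boundary identification. This identification
consists of at most $8n$ gluings. Each multiplies the total weight by an
effective resistance, which lies in $[1/(Cn),Cn]$. The total effect on the
logarithm is $O(n\log n)$, and the claim follows.

Jensen's inequality and the Gibbs property now give, for any fixed $s$,
\[
 |B_n|\,\nu(f_K)-o(n^2)\ \le\ \log\frac{Z_n^s(J+K)}{Z_n^s(J)}\ \le\
 |B_n|\,\nu'(f_K)+o(n^2).\qedhere
\]
\end{proof}

With these two lemmas, the classical convexity arguments for lattice spin
systems (see \cite[Chapter~16]{Geo}) apply despite the tree constraint.

\begin{proof}[Proof of Proposition~\ref{prop: selection}]
(a) By Krein--Milman, $\Gibbs(J)=\{\mu\}$. Apply Lemma~\ref{lemma: limits}.

(b) Let $(U_k)$ be a decreasing base of open neighbourhoods of $\mu$ in the weak
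topology. By Choquet's lemma \cite[Proposition~25.13]{Cho}, the open slices
containing an extreme point of a compact convex set form a neighbourhood base
of that point. The topology is generated by local functions, so there is a
finite-range $K$ with
\[
 \{\nu\in\Gibbs(J):\nu(f_K)\ge\mu(f_K)\}\subset U_k .
\]
By Lemmas~\ref{lemma: monotone} and~\ref{lemma: limits}, all limit points of
$\Gibbs(J+tK)$ as $t\downarrow0$ lie in the set on the left. So a small multiple
$K_k$ of $K$ satisfies $\|K_k\|\le1/k$ and $\Gibbs(J+K_k)\subset U_k$.

By Lemma~\ref{lemma: limits} again, there is $L_k\ge k$ such that
$\P_V^{J+K_k,\eta}[Q]\in U_k$ whenever both sides of $Q$ exceed $L_k$ lattice
units, for all $V\supset Q$ and all $\eta$. Take $K^\delta=K_k$, where $k$ is the
largest index with $L_k\le\delta^{-1/2}$.

(c) For an interaction $J'$, let $I_k(J')$ be the compact interval
$\{\nu(s_{S_k}):\nu\in\Gibbs(J')\}$. Its length is upper semicontinuous in $J'$
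by Lemma~\ref{lemma: limits}, hence measurable. If only the $k$-th coupling is
varied, these intervals are ordered by Lemma~\ref{lemma: monotone}, so all but
countably many are points. By Fubini's theorem, almost surely every $I_k$ is a
point. The expectations of the monomials determine the measure.
\end{proof}

\subsection{Homogenisation}\label{subsec: homog}

Fix a pure phase $\mu$, and write $\ba=\ba_\mu$ and $A=A_\mu$. We measure the
distance from $c$ to $\ba$ by a local subadditive quantity, following the
variational approach to homogenisation \cite{AKM}.

For a finite vertex set $Q$, let $E^+(Q)$ be the set of edges leaving its
vertices rightwards or upwards. Define the \textbf{defect}
\[
 D(c,Q)=\sum_{p\in\{(1,0),(0,1)\}}\ \min_{\psi,\,j}\ \sum_{e\in E^+(Q)}
 \big|c_e(p+\nabla\psi)(e)-(\ba p)(e)-j(e)\big|^2 .
\]
Here $\psi$ is a function vanishing outside $Q$, $j$ is a divergence-free flow,
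and both $\nabla\psi$ and $j$ are supported in $E^+(Q)$.

The defect is subadditive over disjoint sets, and $D(c,Q)\le C|Q|$. It is also
continuous in $c$. Indeed, it is a least-squares residual for the linear map
$(\psi,j)\mapsto c\nabla\psi-j$, which is injective because $j$ is orthogonal to
$\nabla\psi$. Let $Q_L=\{0,\dots,L-1\}^2$.

\begin{lemma}\label{lemma: defect}
We have $\E_\mu D(c,Q_L)=o(L^2)$. If $(J^\delta)$ selects $\mu$ and
$V^\delta\to\Omega$, then every closed axis-parallel square $Q\subset\Omega$
satisfies
\[
 \delta^2\,\E_{V^\delta}^{J^\delta,\eta^\delta}D(c,Q\cap\delta\Z^2)
 \longrightarrow0 .
\]
The same holds under $\mu$, for every such square in $\C$.
\end{lemma}

\begin{proof}
Consider stationary square-integrable functions of $c$ on edges. Suppose that
such a field is orthogonal to the gradients of bounded stationary vertex
functions, and to the rotated gradients of bounded stationary face functions.
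Then it has no divergence and no curl. Its two components are stationary and
harmonic, hence constant by ergodicity.

Let $g$ be the minimiser in \eqref{eq: abar}, taken in the closure of the
gradients. The field $c(p+g)$ is orthogonal to gradients and has mean $\ba p$.
So $c(p+g)-\ba p$ lies in the closure of the rotated gradients. For each $\eps>0$
we can therefore find bounded stationary functions $\psi$ on vertices and $\chi$
on faces such that
\[
 c(p+\nabla\psi)-\ba p-\nabla^\perp\chi
\]
has mean square at most $\eps$ on every edge. Set $\psi$ and $\chi$ to zero within
distance $2$ of the complement of $Q_L$. They become admissible for $D(c,Q_L)$,
with $j=\nabla^\perp\chi$, and only $O(L)$ terms change, by bounded amounts. This
proves the first claim.

Let $Q^\delta=Q\cap\delta\Z^2$. Tile it by translates of $Q_L$, and average over
the $L^2$ positions of the tiling. Subadditivity gives
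\[
 D(c,Q^\delta)\le\frac1{L^2}\sum_{x\in Q^\delta}D(c,x+Q_L)+\frac{CL}{\delta}.
\]
By selection and the continuity noted in Section~\ref{subsec: hidden}, the
conductances seen from a uniform vertex of $Q^\delta$ converge in law to those
of $\mu$. Hence
\[
 \limsup_{\delta\downarrow0}\ \delta^2\,\E D(c,Q^\delta)
 \le\operatorname{area}(Q)\,L^{-2}\,\E_\mu D(c,Q_L).
\]
The same bound holds under $\mu$ by stationarity. Let $L\to\infty$.
\end{proof}

We say that deterministic $\Lambda$-elliptic conductances $c_n$ on
$\delta_n\Z^2$, with $\delta_n\to0$, \textbf{homogenise} in $\Omega$ if
$\delta_n^2D(c_n,Q\cap\delta_n\Z^2)\to0$ for every closed axis-parallel square
$Q\subset\Omega$ with rational corners.

\begin{rmk}\label{rmk: subsequence}
By Lemma~\ref{lemma: defect}, every sequence of mesh sizes has a subsequence
along which the hidden conductances homogenise almost surely. The conditional
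limits obtained below do not depend on the conductances. So it suffices to prove
each convergence statement for a deterministic homogenising sequence, and then
apply bounded convergence.\fin
\end{rmk}

\begin{lemma}\label{lemma: flux}
Let $(c_n)$ homogenise in $\Omega$, and let $U\subset\Omega$ be open. Suppose
that $h_n\to h$ locally uniformly in $U$, and that $h_n$ is $c_n$-harmonic on
each compact subset of $U$ for large $n$. Then
\[
 \En(h_n,\varphi)\longrightarrow\int\ba\nabla h\cdot\nabla\varphi
\]
for every smooth $\varphi$ whose gradient has compact support in $U$. In
particular, $h\circ A^{-1}$ is harmonic in $AU$.
\end{lemma}

\begin{proof}
View $\delta_n^{-1}\nabla h_n$ and $\delta_n^{-1}c_n\nabla h_n$ as piecewise
constant vector fields. Both are bounded in $L^2_{\rm loc}(U)$ by
Lemma~\ref{lemma: estimates}(a), and the first converges weakly to $\nabla h$.

Take a rational square $Q\subset U$, a coordinate vector $p$, and the optimal
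pair $(\psi,j)$ in the defect of $Q^n=Q\cap\delta_n\Z^2$. Harmonicity gives
$\En(h_n,\psi)=0$, and $\sum_ej(e)\nabla h_n(e)=0$ because $j$ is divergence
free. Therefore
\[
 \delta_n\Big|\sum_{e\in E^+(Q^n)}\nabla h_n(e)\,(c_np-\ba p)(e)\Big|
 \le C\,\delta_n\,D(c_n,Q^n)^{1/2}\longrightarrow0 .
\]
So any weak limit of the second field has the same integral as $\ba\nabla h$ over
each such square, and must equal $\ba\nabla h$. This proves the convergence. For
$\varphi$ compactly supported in $U$ the left-hand side vanishes, so
$\nabla\cdot\ba\nabla h=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: domain}}\label{subsec: proof domain}

\begin{proof}[Proof of part (i)]
Let $(c_n)$ homogenise in $\Omega$, let $V_n\to\Omega$, and let
$w_n\to w\in\Omega$. By Lemma~\ref{lemma: estimates}(a) and~(c), the functions
$g_n=\Green_{c_n,V_n}(\cdot,w_n)$ are uniformly bounded away from $w$, and have
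locally uniform subsequential limits in $\Omega\setminus\{w\}$.

Any limit $g$ is non-negative. It solves $\nabla\cdot\ba\nabla g=0$ by
Lemma~\ref{lemma: flux}, and tends to zero at $\partial\Omega$ by
Lemma~\ref{lemma: estimates}(b). By B\^ocher's theorem, it is a multiple of the
Green's function of $-\nabla\cdot\ba\nabla$ with pole at $w$. If
$\varphi\in C_c^\infty(\Omega)$ equals $1$ near $w$, then $\En(g_n,\varphi)=1$.
Lemma~\ref{lemma: flux} gives $\int\ba\nabla g\cdot\nabla\varphi=1$, so the
multiple is $1$.

Since the sequence $w_n$ was arbitrary, $\Green_{c_n,V_n}(z,w)$ converges to
$\kappa_\mu^{-1}\Green_{A\Omega}(Az,Aw)$, locally uniformly off the diagonal. The
claim follows from \eqref{eq: fermions}, Remark~\ref{rmk: subsequence} and the
deterministic bound of Lemma~\ref{lemma: estimates}(c).
\end{proof}

For part (ii), we begin with a single branch.

\begin{lemma}\label{lemma: branch}
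Let $\Omega$ be bounded and simply connected, with locally connected boundary.
Let $(c_n)$ homogenise in $\Omega$, let $V_n\to\Omega$, and let
$z_n\to z\in\Omega$. Then the image under $A$ of the loop-erased walk from $z_n$
to the complement of $V_n$ converges in law to the $\SLE_2$ arc from $Az$ in
$A\Omega$.
\end{lemma}

\begin{proof}
We apply $A$ to the lattice and the domain, and drop it from the notation. Let
$X$ be the walk from $z_n$. Let $f:\D\to\Omega$ be conformal with $f(0)=z$. It
extends continuously to $\overline\D$.

\emph{Step 1: the walk.} Let $U_n$ be discs converging to a disc $U$ whose
closure lies in $\Omega$. Fix a continuous function, and consider its discrete
harmonic extensions from the complement of $U_n$. They are precompact in $U$ by
Lemma~\ref{lemma: estimates}(a). Their limits are harmonic by
Lemma~\ref{lemma: flux}, and have the prescribed boundary values by
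Lemma~\ref{lemma: estimates}(b). Hence exit distributions from $U_n$, for
convergent starting points, converge to the Brownian ones.

Record the position of $X$ each time it has moved by $\eps$ since the previous
record. By the strong Markov property, the records converge jointly to their
Brownian counterparts, as long as they stay $2\eps$ away from $\partial\Omega$.
Between records, both paths move by at most $\eps+o(1)$. Now let
$\eps\downarrow0$. It follows that $X$, stopped on leaving a smooth Jordan domain
with closure in $\Omega$, converges as a curve to stopped Brownian motion. The
stopping is harmless, and the domain may be perturbed by $o(1)$: by
Lemma~\ref{lemma: estimates}(b) and its Brownian analogue, both paths exit close
to where they first approach the boundary.

\emph{Step 2: loop-erasure in a subdomain.} Fix $r<r'<1$. Let $G_n$ be the
component of $z_n$ in the lattice restricted to $f(r'\D)$. Move its vertices by
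$r^{-1}f^{-1}$ and draw its edges straight. For large $n$ this drawing is planar,
since straightening moves an edge by $O(\delta_n^2)$, while disjoint edges are at
distance at least of order $\delta_n$. Translate it by $o(1)$ so that $0$ lies
inside a face incident to $z_n$. This face is a convex quadrilateral. By Step~1
and conformal invariance, the walk on $G_n$ from $z_n$, stopped on leaving $\D$,
converges to Brownian motion.

Theorem~\ref{thm: YY} concerns a single graph, so we nest the $G_n$ inside one
another. Begin with one vertex at $0$. At stage $n$, choose $\lambda_n$ so small
that the face of $\lambda_n^{-1}G_n$ around $0$ contains both $n\D$ and the graph
built so far. Add $\lambda_n^{-1}G_n$, and join its vertex $z_n$ by one edge to a
visible extreme point of the convex hull of the earlier graph. Except at the
first stage, this point lies outside $\lambda_{n-1}^{-1}\overline\D$, because
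$G_{n-1}$ extends beyond $\overline\D$. The union $G$ satisfies the geometric
assumptions of Theorem~\ref{thm: YY}.

Inside $\D$, the graph $\lambda_nG$ is $G_n$ with a dead end of diameter $o(1)$
attached at $z_n$. The walk from $0$ is the walk on $G_n$ from $z_n$, with
excursions into the dead end inserted. Its loop-erasure differs from that of the
walk on $G_n$ only by an initial piece of diameter $o(1)$. So
Theorem~\ref{thm: YY} applies. Let $t_r$ be the time at which the image of $X$
leaves $\D$. We conclude that the loop-erasure of $X[0,t_r]$ converges to the
image under $f(r\,\cdot)$ of the $\SLE_2$ arc in $\D$.

\emph{Step 3: up to the boundary.} Let $t$ be the exit time from $V_n$, so that
$t\ge t_r$ for large $n$. Fix $\eps>0$. Let $N$ be the set of vertices within
distance $\eps'$ of the complement of $V_n$, and let $t'$ be its hitting time. By
Lemma~\ref{lemma: estimates}(b), we may choose $\eps'$ so that
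$\diam X[t',t]\le\eps$ with probability at least $1-\eps$. By the same estimate,
if $r$ is close to $1$ and $n$ is large, then $X[t_r,t]\subset N$ with probability
at least $1-\eps$.

On these two events, the loop-erasures of $X[0,t_r]$ and $X[0,t]$ agree up to
their first vertex in $N$. Their remaining parts both lie in $X[t',t]$, so the
two curves are within distance $\eps$. Since $f(r\,\cdot)\to f$ uniformly on
$\overline\D$ as $r\uparrow1$, the lemma follows.
\end{proof}

Now let $(V_n)$ be a Jordan approximation of $\Omega$, and let $(z_j)$ be a dense
sequence of distinct points of $\Omega$. Run Wilson's algorithm from vertices
closest to $z_1,z_2,\dots$. Let $\alpha_1^n,\alpha_2^n,\dots$ be the successive
loop-erased walks, and let $F_k^n$ be the union of the first $k$ of them with the
boundary polygon. The next lemma is Schramm's finiteness argument \cite{Sch}.

\begin{lemma}\label{lemma: finite}
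For each $\eps>0$ there is $k$, depending only on $\eps$, $\Lambda$, $\Omega$ and
$(z_j)$, with the following property. For large $n$, with probability at least
$1-\eps$, the part of every branch before it reaches $F_k^n$ has diameter at most
$\eps$.
\end{lemma}

\begin{proof}
Given $m$, choose $k$ so that $F_k^n$ is $2^{-m}$-dense in $V_n$ for large $n$. For
$i=m,m+1,\dots$, as long as $2^{-i}\ge\delta_n$, add at stage $i$ the branches from
a $2^{-i-1}$-dense subset of $V_n$ with at most $C4^i$ points. The last of these
subsets is all of $V_n$.

At the start of stage $i$, the current tree together with the complement of $V_n$
is connected, unbounded and $2^{-i}$-dense. By Lemma~\ref{lemma: estimates}(b), a
walk avoids it during a displacement of $C2^{-i}$ with probability at most $1/2$.
So a given branch of stage $i$ travels a distance $i^22^{-i}$ before meeting this
set with probability at most $2^{1-i^2/C}$. A union bound shows that, outside an
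event of probability $\sum_{i\ge m}C4^i2^{-i^2/C}$, every branch reaches $F_k^n$
within diameter $\sum_{i\ge m}2i^22^{-i}$. Take $m$ large.
\end{proof}

\begin{proof}[Proof of part (ii)]
By Proposition~\ref{prop: hidden} and Remark~\ref{rmk: subsequence}, we may
consider the $c_n$-weighted wired tree $T_n$ for a homogenising sequence. We again
apply $A$ and drop it from the notation.

First, $(\alpha_1^n,\dots,\alpha_k^n)$ converges in law to
$(\alpha_1,\dots,\alpha_k)$, by induction on $k$. Indeed, couple the first $k-1$
arcs so that they converge almost surely. Then $V_n\setminus F_{k-1}^n$ is a
discrete domain converging to $\Omega_k$. The latter is simply connected, has
locally connected boundary and contains $z_k$. So Lemma~\ref{lemma: branch} gives
the convergence of the conditional law of $\alpha_k^n$.

Couple the $k$ arcs so that they converge almost surely. Each limiting arc is
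simple, and meets the earlier ones and $\partial\Omega$ only at its endpoint. An
induction over the arcs therefore gives two properties.
\begin{enumerate}
\item If $y_n\in F_k^n$ and $y_n\to y$, then the branch from $y_n$ converges to
the branch from $y$.
\item If $y_n,y_n'\in F_k^n$ have the same limit, then they are joined in $F_k^n$
by paths of vanishing diameter.
\end{enumerate}
For the second property, the polygons satisfy it because they converge to a
Jordan curve, and two points on the last arc are joined along that arc. If only
$y_n$ lies on the last arc, the common limit is the endpoint of $\alpha_k$. We may
then move $y_n$ along a short piece of the arc to $F_{k-1}^n$.

By the first property, the set $\Br_k^n$ of branches from vertices of $F_k^n$
converges to $\Br_k$. By the second, the sets $F_k^n$ are uniformly locally
connected. The slit polygons bounded by $F_k^n$ converge to $\Omega_{k+1}$ in the
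Carath\'eodory sense. For uniformly bounded domains with uniformly locally
connected boundaries, this implies that the normalised Riemann maps converge
uniformly on $\overline\D$ \cite[Corollary~2.4]{Pom}. So their boundary loops
$\Pe_k^n$ converge to $\Pe_k$.

On the event of Lemma~\ref{lemma: finite}, every branch of $T_n$ is a piece of
diameter at most $\eps$ followed by an element of $\Br_k^n$. Similarly, $\Pe(T_n)$
is obtained from $\Pe_k^n$ by inserting excursions around the attached subtrees,
and each of these stays within $\eps$ of its point of attachment. Hence
$(\Br(T_n),\Pe(T_n))$ is within $\eps$ of $(\Br_k^n,\Pe_k^n)$. Let $n\to\infty$, and
then let $\eps\downarrow0$ and $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: plane}}\label{subsec: proof plane}

By Remark~\ref{rmk: subsequence}, we may fix the hidden conductances $c$ and a
sequence $\delta_n$ along which they homogenise in $\C$. We work on
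$\delta_n\Z^2$, and $B_r$ now denotes the lattice square closest to $[-r,r]^2$. Let
$\mathcal A(r,r')$ be the event that no simple path of the tree in $B_{r'}$, with
both ends on $\partial B_{r'}$, visits $B_r$. It depends only on the edges in
$B_{r'}$.

Fix $\eps\in(0,1/4)$. Choose $M$ so large that the bound in
Lemma~\ref{lemma: estimates}(d) is below $\eps$ when $R/r\ge M/2$. Consider first
the $c$-weighted wired tree inside $\partial B_{Mr'}$. Each vertex of a simple path
in this tree lies on the branch from one of the two ends. So if $\mathcal A(r,r')$
fails, some branch starting on $\partial B_{r'}$ visits $B_r$.

Rescale by $1/r'$ and apply Lemma~\ref{lemma: finite} in $(-M,M)^2$, with a dense
sequence avoiding $0$. If $r<r'/2$, then outside an event of probability $\eps$,
such a branch forces one of $k$ arcs to visit $B_{r/r'}$. These arcs converge to
curves that avoid $0$, and neither $k$ nor their limit law depends on $r'$. Hence
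there is $b>0$ such that, for every $r'$ and with $r=br'$,
\[
 \P\big[\mathcal A(r,r')\big]\ge1-2\eps\qquad\text{for large }n .
\]

Let $R$ be so large that $A^{-1}(R\D)$ contains $B_{2Mr'}$. Let $T'$ be the
$c$-weighted wired tree in a Jordan approximation of $A^{-1}(R\D)$. Inside
$B_{Mr'}$, both $T'$ and $T$ are mixtures of $c$-weighted trees of boundary
identifications; for $T$ this is Proposition~\ref{prop: hidden}. By
Lemma~\ref{lemma: estimates}(d), for large $n$ we can couple them so that, with
probability at least $1-4\eps$, they agree in $B_{r'}$ and $\mathcal A(r,r')$ holds.

A bi-infinite simple path in $T$ would violate $\mathcal A(r,r')$ for all large
$n$. Since $\eps$ is arbitrary, $T$ has one end almost surely.

On the good event, no branch of either tree visits $B_r$ after visiting
$\partial B_{r'}$. Take a vertex in the interior of $B_{r'}$, and stop its branches
in $T$ and $T'$ at $\partial B_{r'}$. These are two simple paths in the same
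forest. If they split, their remaining parts form a simple path with both ends on
$\partial B_{r'}$, and this path avoids $B_r$. So the two branches coincide up to
some vertex, after which both stay outside $B_r$. Branches from all other vertices
avoid $B_r$ entirely.

The two sets of branches are therefore within spherical distance $C/r$, also
after applying $A$. By Section~\ref{subsec: proof domain}, $A\Br(T')$ converges to
$\Br_{R\D}$. So the Prokhorov distance between the laws of $\delta_nA\Br(T)$ and
$\Br_{R\D}$ has limit superior at most $4\eps+C/r$. Let $R\to\infty$, then
$r'\to\infty$, and finally $\eps\downarrow0$.\qed

\subsection{Proof of Theorem~\ref{thm: rods}}\label{subsec: proof rods}

In this section, constants $C$ are absolute. In particular, they do not depend on
$\beta$. For a finite vertex set $V$, we let $\partial V$ be the set of edges with
exactly one endpoint in $V$.

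For the interaction \eqref{eq: rods}, the hidden conductances are functions of the
rods:
\[
 c_e=\exp\big(\tfrac12\,o_e(\tau_x+\tau_y)\big),\qquad e=xy .
\]
Let $N(\tau)$ be the number of edges whose ends carry different rods. Put
\[
 U_V(\tau)=\log\frac{\det L_{c,V}}{\det L_{1,V}},\qquad
 Z^\pm(V)=\sum_{\tau=\pm1\text{ off }V}e^{-\beta N(\tau)+U_V(\tau)},
\]
and let $\P_V^\pm$ be the corresponding probability measures. Since
$\sum_{e\ni x}o_e=0$, these are the laws of the rods in the finite-volume model
with constant rods outside $V$. A quarter turn, which flips all spins, shows that
\[
 Z^+(Q_m)=Z^-(Q_m)\eqqcolon e^{m^2p_m}.
\]
For a general shape, $Z^+(V)$ and $Z^-(V)$ differ. This is the obstacle to the
usual Peierls argument. We first show that $U_V$ is additive up to boundary terms.

\begin{lemma}\label{lemma: additive}
There are translation-covariant functions $u_x(\tau)$, bounded by $2$, with the
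following properties for all finite sets $V\subset V'$.
\begin{enumerate}
\item[(a)] If $\tau=\tau'$ on $V$, then
$\big|U_V(\tau')-\sum_{x\in V}u_x(\tau)\big|\le C|\partial V|$.
\item[(b)] If $\tau=\tau'$ off $V$, then
$\big|U_{V'}(\tau)-U_{V'}(\tau')-U_V(\tau)+U_V(\tau')\big|\le C|\partial V|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_e^V(c)$ be the probability that $e$ belongs to the $c$-weighted wired tree
on $V$. It is the derivative of $\log\det L_{c,V}$ with respect to $\log c_e$, and
it increases with $V$ to a limit $\pi_e(c)$. A wired tree on $V$ has $|V|$ edges,
whereas any forest has at most $|V|+|\partial V|$ edges in $E(V)$. Hence
\begin{equation}\label{eq: surface}
 \sum_{e\in E(V)}\big|\pi_e^{V'}(c)-\pi_e^V(c)\big|\le|\partial V|,
\end{equation}
and the same bound holds with $\pi_e$ in place of $\pi_e^{V'}$.

In (b), the two sets of conductances differ only on $E(V)$. Interpolate linearly
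between their logarithms and use \eqref{eq: surface}. For (a), define
\[
 u_x(\tau)=\frac12\sum_{e\ni x}\log c_e\int_0^1\pi_e(c^t)\,\dd t ,
\]
where $c^t$ is the edgewise power. Since
$U_V(\tau)=\sum_{e\in E(V)}\log c_e\int_0^1\pi_e^V(c^t)\,\dd t$, the case
$\tau'=\tau$ follows from \eqref{eq: surface}. Changing $\tau$ off $V$ affects only
the conductances on $\partial V$ among those in $E(V)$, and changes $U_V$ by at
most $2|\partial V|$.
\end{proof}

We prove by induction on $m$ that, for large $\beta$,
\begin{equation}\label{eq: induction}
 \P_{Q_m}^+[\tau_x=-1]\le1/\beta\qquad\text{for all }x .
\end{equation}
The key step turns this information on one square into an estimate for all
shapes inside it.

\begin{lemma}\label{lemma: shapes}
If \eqref{eq: induction} holds for $m$, then every $V\subset Q_m$ satisfies
\[
 \big|\log Z^\pm(V)-p_m|V|\big|\le C\big(m+|\partial V|\big).
\]
\end{lemma}

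\begin{proof}
By the quarter-turn symmetry, it suffices to treat $Z^+$. Tile the plane by
translates of $Q_m$ carrying independent samples of $\P_{Q_m}^+$, and shift the
tiling uniformly. This gives a stationary law $\nu$ with
$\nu[\tau_0=-1]\le1/\beta$.

The entropy per site $h$ of $\nu$ is $m^{-2}$ times the entropy of $\P_{Q_m}^+$. Its
expected number $d$ of disagreeing edges per site is at most
$m^{-2}\E_{Q_m}^+[N]$. Indeed, a disagreement between two tiles has an endpoint
with spin $-1$, so it is counted by $N$ in the tile of that endpoint.
Lemma~\ref{lemma: additive}(a) gives
$\nu(u_0)\ge m^{-2}\E_{Q_m}^+[U_{Q_m}]-C/m$. Altogether,
\[
 h-\beta d+\nu(u_0)\ge p_m-C/m .
\]

Restrict $\nu$ to $V$ and extend by $+1$. The entropy of this law is at least
$h|V|$, by the chain rule in lexicographic order. The expectation of $N$ is at most
$d|V|+|\partial V|/\beta$, and that of $U_V$ is at least
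$\nu(u_0)|V|-C|\partial V|$. The Gibbs variational inequality and $|V|\le m^2$ give
\begin{equation}\label{eq: lower}
 \log Z^+(V)\ge p_m|V|-C\big(m+|\partial V|\big).
\end{equation}

For the upper bound, juxtapose configurations on $V$ and on $Q_m\setminus V$. The
count $N$ is subadditive under this operation, so Lemma~\ref{lemma: additive}(a)
yields
\[
 \log Z^+(V)+\log Z^+(Q_m\setminus V)\le m^2p_m+C\big(m+|\partial V|\big).
\]
Now apply \eqref{eq: lower} to $Q_m\setminus V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rods}]
Assume \eqref{eq: induction} for all $m<n$; for $n\le2$ no assumption will be used.
Suppose that $\tau_x=-1$ under $\P_{Q_n}^+$. Let $I\subset Q_n$ be the cluster of
minus spins of $x$, together with the finite components of its complement. Then $I$
and its complement are connected, so $\partial I$ is dual to a simple polygon. Let
$I^\circ$ be the set of vertices of $I$ with no neighbour outside $I$. The spins are
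$-1$ on $I\setminus I^\circ$ and $+1$ on the outer neighbours of $I$. For a fixed set
$I$, call this last event $E_I$.

Fix the spins outside $I$. We compare $E_I$ with the event on which
$I\setminus I^\circ$ carries $+1$ instead. This removes $|\partial I|$ disagreeing
edges and changes the boundary condition of $I^\circ$. We have
$|I\setminus I^\circ|\le|\partial I|$ and $|\partial I^\circ|\le4|\partial I|$, so the
two parts of Lemma~\ref{lemma: additive} give
\[
 \P_{Q_n}^+[E_I]\le e^{-(\beta-C)|\partial I|}\,\frac{Z^-(I^\circ)}{Z^+(I^\circ)} .
\]
If $I^\circ$ is empty, the ratio is $1$. Otherwise, $I^\circ$ fits in a translate of
$Q_m$ with $m\le n-2$ and $m\le|\partial I|$. By Lemma~\ref{lemma: shapes}, the ratio
is then at most $e^{C|\partial I|}$. There are at most $k3^k$ sets $I\ni x$ with
$|\partial I|=k$. Hence
\[
 \P_{Q_n}^+[\tau_x=-1]\le\sum_{k\ge4}k\,3^k\,e^{-(\beta-C)k}\le\frac1\beta
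\]
once $\beta$ exceeds an absolute constant. This completes the induction.

Apply Lemma~\ref{lemma: limits} to the squares $Q_n$ with horizontal rods outside.
It gives an element of $\Gibbs(J)$ under which $\tau_0=-1$ has probability at most
$1/\beta$. A continuous affine function attains its minimum at an extreme point, so
some pure phase $\mu$ has the same property.

Under $\mu$, both ends of a given edge carry horizontal rods with probability at
least $1-2/\beta$. Let $t=\exp(-1)+2\exp(1)/\beta$, which is less than $1$ for large
$\beta$. Then $\E_\mu[c_e^{-1}]\le t$ for horizontal $e$, and $\E_\mu[c_e]\le t$ for
vertical $e$. By \eqref{eq: means}, we have $(\ba_\mu)_{11}\ge1/t>1$ and
$(\ba_\mu)_{22}\le t<1$.
\end{proof}

\end{document}
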